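\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bb}{\mathfrak b}
\newcommand{\CC}{\mathcal C}
\newcommand{\step}[1]{\bigskip\noindent\textbf{Step #1.}}

\begin{document}

\title[The Specht problem for $G$-graded algebras]{The Specht problem for arbitrary $G$-graded algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $G$ be a finite group and $F$ a field of characteristic zero. We prove that the $G$-graded polynomial identities of every $G$-graded associative $F$-algebra follow from finitely many of them. Aljadeff and Kanel-Belov proved this for algebras which satisfy an ordinary polynomial identity, and left the general case open.
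\end{abstract}

\section*{Introduction}

In this article we solve the Specht problem for associative algebras graded by a finite group $G$ over a field $F$ of characteristic zero. For trivial $G$ the solution is due to Kemer \cite{Ke}. Aljadeff and Kanel-Belov \cite{AB} extended it to graded algebras which are PI as ordinary algebras (for abelian $G$ see also Sviridova \cite{Sv}), and in the introduction of their paper they record the remaining case as open. Karasik \cite{Ka} raises the same question in the wider setting of Hopf actions.

The remaining case has no ungraded counterpart. Consider the algebra of infinite matrices with finitely many nonzero entries, with the elementary $\mathbb Z_2$-grading given by the tuple $(0,1,1,1,\dots)$. It contains matrix algebras of all sizes, so it satisfies no ordinary identity. Yet it satisfies $[y_1,y_2]z[y_3,y_4]=0$, where the $y_i$ are even and $z$ is odd.

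The proof in \cite{AB} rests on the representability theorem. That theorem reduces questions on identities to finite dimensional algebras, and ultimately to the $G$-simple ones, which were described by Bahturin, Sehgal and Zaicev \cite{BSZ} and shown to be determined by their identities by Aljadeff and Haile \cite{AH}. An algebra like the one above has no finite dimensional model, so a different approach is needed.

Let us fix the terminology. We write $\Omega=\oplus_{g\in G}\Omega_g$ for the free associative algebra, without $1$, on countably many variables of each degree $g\in G$. A $T$-space is a subspace of $\Omega$ stable under the graded endomorphisms, and a $T$-ideal is a $T$-space which is an ideal. The graded identities of a $G$-graded algebra $B$ form a $T$-ideal $\Id_G(B)$. Our main result is the following.

\medskip

\noindent THEOREM: Let $G$ be a finite group and $F$ a field of characteristic zero. Then every $G$-graded $T$-ideal, and more generally every $G$-graded $T$-space, is finitely generated. In particular, the graded identities of any $G$-graded associative $F$-algebra have a finite basis.

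\medskip

For trivial $G$ the assertion on $T$-spaces is a theorem of Shchigolev \cite{Sh}.

We obtain the theorem from a stronger statement, Theorem \ref{main}, which bounds the degrees of the syzygies of every order. The stronger statement is the one that can be proved by induction. Its use to control torsion submodules follows an idea of Nagpal, Sam and Snowden \cite{NSS} in the theory of twisted commutative algebras. An induction which passes from a generic part to diagonals and degenerate loci also appears in the work of Feigin, Kanel-Belov and Khoroshkin \cite{FKK} on tensor modules over Lie algebras of vector fields.

In section 1 we set up the homological language and introduce \emph{types}. These play the role of the $G$-simple algebras, and may be thought of as elementary gradings in which some multiplicities are infinite. Section 2 contains the proof. The key point is that in a block of infinite size one can detect, by substitutions, which variable follows a given one. This makes a certain multiplication map injective, and the injectivity cancels most of the homology. In the last section we draw some consequences and show that the hypotheses are needed.

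\section{Preliminaries}

The statements we prove are unaffected by extension of scalars, so we assume that $F$ is algebraically closed. We begin with the results from PI theory which we use. We count $0$, but not the whole free algebra, among the ordinary verbally prime $T$-ideals.

\begin{theorem}\label{kemer}
\begin{enumerate}
\item \cite{Ke} Ordinary $T$-ideals satisfy the ascending chain condition. A nonzero ordinary $T$-ideal $\Gamma$ contains a finite product of $T$-ideals, each of which contains $\Gamma$ and is either verbally prime or the whole free algebra.
\item (see \cite{Be}) For every nonzero verbally prime $T$-ideal $P$ there is a multilinear polynomial $c\notin P$ which is central modulo $P$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{AB}
\cite{AB} The $G$-graded $T$-ideals which contain a nonzero ordinary identity satisfy the ascending chain condition. Each of them is the ideal of graded identities of the Grassmann envelope of a $\mathbb Z_2\times G$-graded algebra which is finite dimensional over an extension of $F$. An affine $G$-graded PI algebra has the same graded identities as a $G$-graded algebra which is finite dimensional over an extension of $F$.
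\end{theorem}

The radical of a finite dimensional $G$-graded algebra is graded and nilpotent. By \cite{BSZ}, the finite dimensional $G$-simple algebras over an algebraically closed extension of $F$ are defined over $F$. Hence:

\medskip

\noindent $(*)$ If $\Gamma$ is the $T$-ideal of an affine $G$-graded PI algebra, then $\Gamma$ contains a finite product of ideals $\Id_G(B)\supseteq\Gamma$, with $B$ finite dimensional over $F$ and $G$-simple or zero.

\medskip

This applies in particular to every $\Gamma$ containing the identities of a finite dimensional algebra, since such a $\Gamma$ contains Capelli identities and is therefore determined in finitely many variables.

\begin{definition}
A \emph{$T$-module} $M$ consists of finite dimensional spaces $M[Y]$, one for each finite set $Y$ of graded variables, together with linear substitution maps
$$M[Y]\to M[Y'],\qquad f(y_1,\dots,y_n)\mapsto f(w_1,\dots,w_n),$$
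compatible with composition. Here $w_i$ is a nonempty monomial of the same degree as $y_i$, and each variable of $Y'$ occurs exactly once in $w_1\cdots w_n$. If $\Gamma$ is a $T$-ideal, we call $M$ a \emph{$\Gamma$-module} if $f(w_1,\dots,w_n)=0$ whenever some $w_i$ lies in $\Gamma$.
\end{definition}

Thus a $T$-module is a right module over the operad of $G$-graded associative algebras. By multilinearity it can be evaluated on the free algebra $\Omega(V)$ on any $G$-graded space $V$, and we write $M(V)$ for the value. With the usual sign rule it can also be evaluated on free superalgebras and free differential graded algebras. Evaluation is exact in $M$.

The algebra $\Omega$ is a $T$-module whose submodules are the $T$-spaces. Tensor products are formed pointwise. The module generated by an element $f(y_1,\dots,y_r)$ is a quotient of $\Omega_{g_1}\otimes\cdots\otimes\Omega_{g_r}$, where $g_i=\deg y_i$.

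For a $G$-graded space $U$ let $\CC=\CC(U)$ be the standard free resolution of the algebra $U$ with zero multiplication (see \cite{LV}). It is the free algebra on the symbols $[u_1|\cdots|u_k]$, $k\geq1$, which are multilinear in the \emph{letters} $u_i\in U$. Such a generator has weight $k$, homological degree $k-1$, and $G$-degree $\deg u_1\cdots\deg u_k$. The differential is
$$[u_1|\cdots|u_k]\mapsto\sum_{0<i<k}\pm[u_1|\cdots|u_i]\,[u_{i+1}|\cdots|u_k].$$
We put $H_i(M)=H_i(M(\CC))$. This is a polynomial functor of $U$, graded by weight, and we call it \emph{bounded} if it vanishes in all large weights. Note that an element of $M(\CC)_i$ involves at most $i$ generators of weight greater than $1$, of total weight at most $2i$.

\begin{definition}
A $T$-module $M$ is \emph{of finite type} if $H_i(M)$ is bounded for every $i$.
\end{definition}

\begin{theorem}\label{main}
For every finite group $G$, every finitely generated $T$-module is of finite type.
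\end{theorem}

The space $H_0(M)$ is the quotient of $M$ by the span of the elements obtained by substituting a product for a variable. So $H_0(M)$ is bounded if and only if $M$ is finitely generated. The long exact sequence and the K\"unneth formula now give the following facts, which we use freely.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If two terms of a short exact sequence are of finite type, so is the third. Tensor products and direct summands of modules of finite type are of finite type.
\item Let $W\to E$ be a map with $W$ finitely generated, and suppose $E$ and the cokernel are of finite type. Then the kernel is finitely generated. If it is of finite type, so is $W$.
\item If all finitely generated $\Gamma$-modules are of finite type, then they are noetherian.
\end{enumerate}
\end{lemma}

In particular Theorem \ref{main} implies the theorem of the introduction.

Our next lemma handles nilpotent extensions. Its proof is a module version of Lewin's embedding \cite{Le}.

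\begin{lemma}\label{nilpotent}
Let $R$ be a $T$-ideal. If all finitely generated $R$-modules are of finite type, so are all finitely generated $R^k$-modules.
\end{lemma}

\begin{proof}
Let $j(W)$ be the largest number of variables of an element of $W$ which can be replaced simultaneously by elements of $R$ with a nonzero result. It is finite for a finitely generated $R^k$-module $W$. We show by induction on $j=j(W)$ that a finitely generated $W$ is of finite type. The case $j=0$ is the hypothesis.

Let $j>0$. Let $V'$ be a copy of $V$ and let $\delta$ be the derivation sending $x$ to its copy $x'$. The part of $W(V\oplus V')$ of degree $j$ in $V'$ is a $T$-module, on which a substitution $x\mapsto w$ acts together with $x'\mapsto\delta w$. Let $E$ be its quotient by the submodule of those elements which vanish whenever the primed variables are replaced by elements of $R$.

If the $j$ primed variables are held fixed, the elements of $E$ form a finitely generated $T$-module $D$ in the other variables. It is an $R$-module by the maximality of $j$. Filter $E(\CC)$ by the total weight of the primed generators. The associated graded complex is a direct summand of a finite sum of complexes $D(\CC)\otimes V_\CC^{\otimes j}$, where $V_\CC$ is the space of generators of $\CC$ with zero differential. Hence $E$ is of finite type.

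Let $W_j\subseteq W$ be the span of the elements $h(r_1,\dots,r_j,\dots)$ with $r_i\in R$. By induction $W/W_j$ is of finite type, so $W_j$ is finitely generated. For multilinear $f\in W_j$ let $\varphi(f)\in E$ be the sum over all ways of priming $j$ variables of $f$. If the primed variables miss one of the $r_i$, the corresponding term is zero in $E$, again by the maximality of $j$. It follows that $\varphi$ commutes with substitutions: the terms in which two primes fall in one substituted monomial miss some $r_i$.

By the definition of $E$ we have $j(\ker\varphi)<j$. Substituting $j$ elements of $R$ in an element of $E$ gives a sum of terms $h(\delta r_1,\dots,\delta r_j,\dots)=\varphi(h(r_1,\dots,r_j,\dots))$, so $j(\operatorname{coker}\varphi)<j$. Now apply Lemma \ref{basic}(2) and induction.
\end{proof}

The following lemma isolates the variable adjacent to a given one. It uses a familiar device from the theory of generalized identities \cite{Ma}. We shall also use its mirror image.

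\begin{lemma}\label{separation}
For each $k$ there is a nonzero ordinary multilinear polynomial $q$ with the following property. Let $\Lambda$ be an algebra, $M$ a right $\Lambda$-module and $N_0,\dots,N_k$ left $\Lambda$-modules. Let $h_0,\dots,h_k$ be multilinear maps on $M\times N_0\times\cdots\times N_k$ such that
$$h_i(ma,\dots,n_i,\dots)=h_i(m,\dots,an_i,\dots)\quad(a\in\Lambda),\qquad \sum_i h_i=0.$$
Then $h_0(m\,q(a_1,\dots,a_s),n_0,\dots,n_k)=0$ for all $a_1,\dots,a_s\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the ordinary free algebra with $1$ on infinitely many variables. A tensor $\omega=\sum u_t\otimes v_t$ acts on $\Phi$ by $a\mapsto\sum u_tav_t$. If $y$ is a new variable, the map $a\mapsto aya_1-a_1ya$ has kernel $Fa_1$. By iteration, if $a_1,\dots,a_s$ are linearly independent homogeneous elements, there is a homogeneous tensor which kills all of them except a prescribed one. After multiplying on both sides we get homogeneous $\eta_1,\dots,\eta_s$ with $\eta_l(a_j)=\delta_{lj}b$, where $b\neq0$. Then
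$$\omega(a)=bya-\sum_l\eta_l(a)\,y\,a_l$$
kills every $a_j$. Moreover $\omega$ is homogeneous, and equals $by\otimes1$ plus terms whose second factor has positive degree.

Let $\omega^{(i)}$ replace a map $h$ by $\sum h(mu_t,\dots,v_tn_i,\dots)$, where the variables of $\Phi$ take arbitrary values in $\Lambda$. For $i=k,\dots,1$ in turn, apply $\omega^{(i)}$ to the relation. Choose $\omega$ as above, so that it kills the finitely many monomials already inserted to the right of $m$. This removes $h_i$.

What remains is a relation $\sum_\beta h_0(ma_\beta,n_0,\beta_1n_1,\dots,\beta_kn_k)=0$, where $\beta$ runs over tuples of monomials. The coefficient $a_{(1,\dots,1)}$ is nonzero and has larger degree than the others. Apply $\eta^{(0)}$, where $\eta$ kills the other coefficients but not this one, and linearize.
\end{proof}

\begin{lemma}\label{ideal}
Let $P$ be an ordinary verbally prime $T$-ideal and $p\notin P$ a multilinear polynomial. There are multilinear polynomials $q_1,\dots,q_n\notin P$ such that
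$$q_1(\Lambda)\,\mathfrak i\,q_2(\Lambda)\,\mathfrak i\cdots q_n(\Lambda)\,\mathfrak i=0$$
whenever $\Lambda$ satisfies $P$ and $\mathfrak i$ is an ideal of $\Lambda$ which satisfies $p$.
\end{lemma}

\begin{proof}
Suppose $P=0$, and let $x_1\cdots x_n$ occur in $p$. Write $p=\sum x_jp_j$ and apply Lemma \ref{separation} to $\sum mx_jp_j=0$, with $m$ in the unital hull of $\Lambda$ and $x_j\in\mathfrak i$. We get $q_1(\Lambda)\,\mathfrak i\,p_1(\mathfrak i)=0$. Repeat the argument with $p_1$ in place of $p$ and with $m$ in the right ideal $q_1(\Lambda)\mathfrak i$, and so on.

Suppose $P\neq0$. Let $\Gamma$ be the ideal of $\mathbb Z_2$-graded identities common to all the algebras $\Lambda\oplus\mathfrak it$, where $t$ is central and odd and $t^2=1$. By Theorem \ref{AB}, $\Gamma$ is the ideal of identities of the Grassmann envelope of a finite dimensional algebra. Let $B=B_0\oplus B_1$ be a graded simple quotient of that algebra, decomposed according to the $\mathbb Z_2$-grading just introduced. If $B_1\neq0$ then $B_0=B_1^2$. Since $p$ evaluated on products of two odd variables lies in $\Gamma$, the envelope of $B_0$ then satisfies $p$. In either case $p(y_1,y_2,\dots)x$, with $y_i$ even and $x$ odd, vanishes on the envelope of $B$. So its values lie in the envelope of the radical, and we may take $q_1=\dots=q_n=p$ for large $n$.
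\end{proof}

We now introduce two families of types. Each type $\tau$ comes with a $T$-ideal $P_\tau$, an algebra $A$, a set of vertices, and a family of ideals of $A$ which we call \emph{deep}.

\begin{definition}
A \emph{simple type} is an ideal $P_\tau=\Id_G(B)$, where $B$ is finite dimensional and $G$-simple or zero. Simple types are ordered by reverse inclusion. We put $A=\Omega/P_\tau$, and the deep ideals are the images of the $T$-ideals which strictly contain $P_\tau$. There is a single vertex $v$, which we call \emph{finite}. We set $vg=v$ and $A^v_g=A_g$. To \emph{read} a polynomial at $v$ means to reduce it modulo $P_\tau$.
\end{definition}

\begin{definition}
A \emph{vertex type} is a function $\tau$ on $G$ whose values are ordinary verbally prime $T$-ideals or the symbol $*$, which is regarded as strictly containing every ideal. We write $\tau'\leq\tau$ if, for some $k\in G$, we have $\tau'(kv)\supseteq\tau(v)$ for all $v$. We identify types which differ by a left translation. The \emph{vertices} of $\tau$ are the $v\in G$ with $\tau(v)\neq*$. A vertex is \emph{infinite} if $\tau(v)=0$ and \emph{finite} otherwise.

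For each variable $x$ and each $v\in G$ draw an arrow from $v$ to $v\deg x$. Let $A$ be the algebra of nonempty paths, modulo the paths which meet a point that is not a vertex, and modulo the values of $\tau(u)$ on the loops at $u$, for every vertex $u$. Let $A^v_g$ be the span of the paths from $v$ to $vg$. To \emph{read} a polynomial at $v$ means to replace each monomial by the corresponding path starting at $v$. This gives surjections of $T$-modules $\Omega_g\to A^v_g$. The ideal $P_\tau$ consists of the polynomials all of whose readings vanish.

Let $K$ be the stabilizer of $\tau$ under left translation. Readings at $v$ and at $kv$, $k\in K$, have the same kernel, and we call $Kv$ the \emph{class} of $v$. For a vertex $u$ and a multilinear $p\notin\tau(u)$, let $\langle p\rangle_u$ be the ideal of $A$ generated by $p(A^u_e)$. A deep ideal is the intersection of the $K$-translates of a finite product of ideals $\langle p\rangle_u$.
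\end{definition}

In both families, products and finite intersections of deep ideals contain deep ideals. We write $\dd^v_g=\dd\cap A^v_g$. A statement holds for \emph{deep enough} $\dd$ if it holds for all $\dd$ inside some deep ideal. By Theorems \ref{kemer} and \ref{AB} both families satisfy the descending chain condition, and hence so do their finitely generated down-sets.

Fix a finite set $\Sigma$ of types from one family, and a maximal element $\tau\in\Sigma$ with $P_\tau\neq\Omega$. Let $\mathcal L$ be the down-set generated by $\Sigma$ with $\tau$ removed, and put
$$R=\bigcap_{\sigma\in\Sigma}P_\sigma .$$
A $T$-ideal is \emph{small} if it contains a finite product of ideals $P_\sigma$ with $\sigma\in\mathcal L$. A module is \emph{small} if it is a $J$-module for some small $J$.

\begin{lemma}\label{deep}
Let $\dd$ be a deep ideal and $J$ a small $T$-ideal.
\begin{enumerate}
\item There is a small $T$-ideal all of whose readings lie in $\dd$.
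\item If $\dd$ is deep enough, every element of $\dd^v_g$ is the reading at $v$ of an element of $J$ whose readings outside the class of $v$ vanish.
\item For a vertex type, a vertex $u$ and a multilinear $p\notin\tau(u)$, the ideal generated by $p(\dd^u_e)$ contains a deep ideal.
\item Let $u$ be a finite vertex. Let $\Theta_u$ be the set of elements of $\dd^u_e$ which are central in $A$ (for a simple type) or in $A^u_e$ (for a vertex type). Then for every $n$ the ideal generated by $\Theta_u^n$ contains a deep ideal.
\item For a simple type, let $\Tr$ be the trace of the regular representation of $B$. There is a deep ideal which, as a set of functions on $B$, is closed under multiplication by $\Tr(w)$ for all polynomials $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be a simple type. Part (1) follows from $(*)$. A $T$-ideal not contained in $P_\tau$ takes values spanning $B$. So $J\not\subseteq P_\tau$, which gives (2).

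For (4), take an ordinary central polynomial for the largest matrix block of $B$. Its values span an ideal of the center which contains an idempotent $\varepsilon\neq0$. Since $\Tr$ vanishes on $B_g$ for $g\neq e$, the $e$-component of $\varepsilon$ is nonzero. The $e$-component of a central element is central, hence a scalar. So there is a multilinear graded nonidentity with scalar values. Evaluating it on $\dd$ gives a nonzero scalar function in $\Theta_u$, and (4) follows.

For (5), take a multilinear nonidentity $f$ of $B$ which alternates in a set of $\dim B_g$ variables of degree $g$ for every $g$. Such an $f$ is constructed in step (1) of the proof in \cite[\S2]{AH}. For $w$ of degree $e$, the sum of the polynomials $f|_{x\mapsto wx}$ over the alternating variables $x$ equals $\Tr(w)f$. So the $T$-ideal generated by $f$ will do.

Now let $\tau$ be a vertex type. For (1) it suffices to treat an ideal $\langle p\rangle_u$. Apply Theorem \ref{kemer}(1) to the $T$-ideal generated by $\tau(u)$ and $p$, and let $P_1\cdots P_t$ be the resulting product. Define $\tau_i<\tau$ by changing $\tau(u)$ to $P_i$, or to $*$ if $P_i$ is the whole free algebra. In the first case the readings of $P_{\tau_i}$ lie in the ideal generated by $P_i(A^u_e)$. In the second they are combinations of paths meeting $u$, so the readings of $P_{\tau_i}^3$ lie in the ideal generated by $A^u_e$. Hence the readings of $P_{\tau_1}^3\cdots P_{\tau_t}^3$ lie in $\langle p\rangle_u$.

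For (2), let $\sigma\in\mathcal L$ and $v'\in G$, or let $\sigma=\tau$ and $v'\notin Kv$. By the maximality of $\tau$ there is $h\in G$ with $\sigma(v'h)\not\subseteq\tau(vh)$. Choose a multilinear $p\in\sigma(v'h)\setminus\tau(vh)$, taking for $p$ a variable if $\sigma(v'h)=*$. The polynomials in $\Omega_h\,p(\Omega_e)\,\Omega_{h^{-1}}$ vanish when read at $v'$ for the type $\sigma$. Read at $v$ for the type $\tau$, they span the loops at $v$ in $\langle y\rangle_v\langle p\rangle_{vh}\langle y\rangle_v$, where $y$ is a variable. A suitable finite product of these spaces, multiplied on the right by arbitrary polynomials, consists of elements of $J$ of the required kind. This proves (2).

Part (3) is Lemma \ref{ideal}, applied to the quotient of $A^u_e$ by the ideal generated by $p(\dd^u_e)$. Part (4) follows from (3), taking for $p$ a product of $n$ copies, in disjoint variables, of the central polynomial of Theorem \ref{kemer}(2).
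\end{proof}

Apply (2) with $J=\bigcap_{\sigma\in\Sigma\setminus\{\tau\}}P_\sigma$. The lift in (2) is then unique modulo $R$. So for deep enough $\dd$ we may, and always will, regard
$$\bigoplus_v\dd^v_g\subseteq(\Omega/R)_g$$
as a submodule, where $v$ runs over the classes of vertices. Each summand is stable under multiplication by $\Omega_e$ on both sides. By (1) the quotient is small, and so is $A^v_g/\dd^v_g$. By (2), a given small $R$-module is killed by substituting elements of $\dd^v_g$, if $\dd$ is deep enough.

For an infinite vertex $u$ we put $\Theta_u=\dd^u_e$. Then
$$\Theta(\dd)=\bigoplus_u\Theta_u,$$
summed over the classes of vertices, is a subalgebra of $(\Omega/R)_e$.

\section{Proofs}

Our goal is the following statement, first for simple types and then for vertex types.

\begin{proposition}\label{types}
For every finite set $\Sigma$ of types from one family, the finitely generated $R$-modules are of finite type.
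\end{proposition}

Theorem \ref{main} is the case in which $\Sigma$ consists of the vertex type with all values $0$, for then $R=0$.

We use induction on the down-set generated by $\Sigma$. If $R=\Omega$ there is nothing to prove. Otherwise we choose $\tau$ as in section 1. By induction and Lemma \ref{nilpotent}, \emph{finitely generated small modules are of finite type, and hence noetherian}. In particular the modules $\dd^v_g$ are finitely generated. The proof proceeds in the following steps.

\begin{enumerate}
\item We define the rank and the level of a module, on which we make a second induction.
\item We filter the module so that its factors have a uniform presentation.
\item We replace each factor by a saturated module $E$.
\item We show that $E$ is of finite type if $\tau$ is a simple type.
\item We deduce Theorem \ref{main} for $\Gamma$-modules, where $\Gamma$ contains an ordinary identity.
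\item We show that $E$ is of finite type if $\tau$ is a vertex type with an infinite vertex.
\end{enumerate}

\step{1} Let $W$ be an $R$-module and $f\in W[Y]$. Take $\theta\in\Theta(\dd)$, written in variables outside $Y$. For $x\in Y$ let $\lambda_x$ and $\rho_x$ act by the substitutions $x\mapsto\theta x$ and $x\mapsto x\theta$. These commute, so a polynomial $p$ in the $\lambda_x$ and $\rho_x$ gives an element $p(\theta)f$.

Let $\Ann f$ be the ideal of those $p$ such that, for deep enough $\dd$, we have $p(\theta)f=0$ for all $\theta\in\Theta(\dd)$. As this ideal is finitely generated, one $\dd$ serves for all its elements. Let $\Supp f$ be its zero set. A point is \emph{diagonal} if $\lambda_x=\rho_x$ for all $x$, and this number is then the \emph{value} of $x$. The \emph{rank} of $f$ is the largest number of distinct nonzero values at a diagonal point of $\Supp f$, and is $0$ if $\Supp f$ is empty. The rank of $W$ is the supremum of the ranks of its elements.

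We may replace $\theta$ by $\phi(\theta)$, for any $\phi\in tF[t]$. So $\Supp f$ is stable under applying $\phi$ to all coordinates. A closed set with this property is a finite union of linear subspaces, each defined by equating some coordinates to each other or to $0$. We call such a set an \emph{arrangement}.

Clearly $\Supp(f+f')\subseteq\Supp f\cup\Supp f'$. If $w_1,\dots,w_n$ are monomials and $x'$ follows $x$ in one of them, then $\rho_x-\lambda_{x'}$ kills $f(w_1,\dots,w_n)$. So at a diagonal point of $\Supp f(w_1,\dots,w_n)$ all variables of each $w_i$ have the same value, and these values form a diagonal point of $\Supp f$. It follows that a finitely generated module has finite rank, equal to the largest rank of a generator. The rank does not increase on passing to submodules or quotients.

A variable $y$ of $f$, of degree $g$, is \emph{closed} if for deep enough $\dd$ the element $f$ is killed by substituting $\dd^v_g$ for $y$, for every $v$ such that $vg$ is an infinite vertex. Otherwise $y$ is \emph{open}. A module has \emph{level} at most $l$ if it is generated by finitely many elements, each with at most $l$ open variables.

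We prove that an $R$-module $W$ of rank at most $m$ and level at most $l$ is of finite type, by lexicographic induction on $(m,l)$. We may assume that $W$ is generated by one element $f(y_1,\dots,y_r)$, with at most $l$ open variables.

\step{2} We consider modules of the form
\begin{equation}\label{Pi}
\Pi=\dd^{v_1}_{g_1}\otimes\cdots\otimes\dd^{v_a}_{g_a}\otimes M_0,\qquad a\geq1,
\end{equation}
where $M_0$ is a finitely generated small $R$-module. Given $\theta$, let $\lambda_i$ and $\rho_i$ multiply the $i$-th factor by $\theta$ on the left and on the right. Diagonal points and values are defined for these coordinates as before.

\begin{lemma}\label{filtration}
The module $W$ has a finite filtration, each factor of which is either finitely generated and small, or of the form $\Pi/N$ with the following properties.
\begin{enumerate}
\item At most $l$ of the vertices $v_ig_i$ are infinite.
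\item There is an ideal $\bb\subseteq F[\lambda_1,\rho_1,\dots,\lambda_a,\rho_a]$ with $\bb(\theta)\Pi\subseteq N$ for all $\theta\in\Theta(\dd)$. Its zero set is an arrangement, each diagonal point of which has at most $m$ distinct values, \emph{zero included}.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $W$ is a quotient of $\bigotimes_i(\Omega/R)_{\deg y_i}$. Choose a deep enough $\dd_0$, and filter each tensor factor by the summands $(\dd_0)^v_g$ and the small quotient. For a closed $y_i$ we first factor out the summands with $vg$ infinite, which map to zero in $W$.

We obtain a filtration by \emph{boxes}. By a box we mean a tensor product of subquotients of the $(\Omega/R)_{\deg y_i}$, stable under multiplication by $\Omega_e$ on both sides, each of which is either small or a component of a deep ideal. The corresponding factor of $W$ is the quotient of the box by a submodule $N$, and $\Ann f$ maps the box into $N$. Condition (1) holds for all these boxes and for those constructed below.

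We argue by induction on the number $a$ of tensor factors of a box which are not small. If $a=0$ we are done. Otherwise let $M_0$ be the product of the small factors. For deep enough $\dd$ the module $\Pi=\Pi(\dd)$ of \eqref{Pi} lies in the box, and the quotient is filtered by boxes with smaller $a$. So it suffices to verify (2) for $\Pi/(\Pi\cap N)$, for some $\dd$.

Let $\bb$ be the ideal of all $p$ such that, for deep enough $\dd$, we have $p(\theta)\Pi(\dd)\subseteq N$ for all $\theta\in\Theta(\dd)$. One $\dd$ serves for all of $\bb$, and the zero set $Z$ of $\bb$ is an arrangement. A deep enough $\theta$ kills the small factors. So each point of $Z$, extended by zeros, lies in $\Supp f$.

We \emph{claim} that $\rho_ip\in\bb$ implies $p\in\bb$, and likewise for $\lambda_i$. Granting this, no component of $Z$ lies in a coordinate hyperplane. Hence $Z$ is stable under adding one scalar to all coordinates. A diagonal point of $Z$ can therefore be moved so that all its values are nonzero, and since $f$ has rank at most $m$, (2) follows.

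To prove the claim, put $u=v_ig_i$ and fix elements in all tensor factors except the $i$-th. For $w\in\dd^{v_i}_{g_i}$ let $h_\theta(w)$ be the class modulo $N$ of the result of applying $p(\theta)$ to the resulting tensor. This is a polynomial function of $\theta$ of degree at most $n=\deg p$. We are given that
$$h_\theta(w\theta)=0\quad\text{for all }w\text{ and all }\theta\in\Theta(\dd).$$
Only the component of $\theta$ in $\Theta_u$ contributes to $w\theta$.

Suppose $u$ is finite. Write $h_{\theta+t\theta'}=\sum_{j\leq n}t^jh_j$. Comparing coefficients gives $h_n(w\theta')=0$ and $h_{j-1}(w\theta')+h_j(w\theta)=0$. Since $\theta$ and $\theta'$ commute at $u$, descending induction gives $h_\theta(w\theta'^{\,n+1})=0$. By polarization, $h_\theta$ kills $\dd^{v_i}_{g_i}\Theta_u^{n+1}$. By Lemma \ref{deep}(4) and centrality, this space contains $(\dd')^{v_i}_{g_i}$ for some deep $\dd'$.

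Suppose $u$ is infinite. Fix the components of $\theta$ outside $\Theta_u$. Take the part of $h_\theta$ of degree $k$ in the component in $\Theta_u$, and let $h^{(k)}$ be its polarization. Then
$$\sum_{j=0}^k h^{(k)}(\theta_0,\dots,\widehat{\theta_j},\dots,\theta_k;\,w\theta_j)=0\qquad(\theta_j\in\dd^u_e).$$
By Lemma \ref{separation} with $\Lambda=A^u_e$, the map $h^{(k)}$ vanishes when its last argument lies in $\dd^{v_i}_{g_i}\,q(A^u_e)\,\dd^u_e$. This space contains the paths from $v_i$ to $u$ in $\dd\langle q\rangle_u\dd$.

In both cases $h_\theta$ kills $(\dd')^{v_i}_{g_i}$, for a deep $\dd'$ which is independent of $\theta$ and of the elements we fixed. So $p\in\bb$. The argument for $\lambda_i$ is symmetric.
\end{proof}

If $m=0$, the zero set of $\bb$ has no diagonal point. Being an arrangement it is then empty, so $\Pi/N=0$ and we are done. From now on $m\geq1$, and we must show that a module $\Pi/N$ as in the lemma is of finite type.

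\step{3} We embed $\Pi$ in a larger module $M$. For a vertex type put
$$M=A^{v_1}_{g_1}\otimes\cdots\otimes A^{v_a}_{g_a}\otimes M_0.$$
For a simple type we use the same formula with $A$ replaced by the $T$-module $\widehat A$ of functions on $B$ spanned by the expressions
\begin{equation}\label{trace}
\Tr(w_1)\cdots\Tr(w_k)\,w_0 .
\end{equation}
Here the $w_j$ are monomials, $w_0$ may be $1$, and at least one variable occurs. By Lemma \ref{deep}(4),(5), for any deep $\dd$ there is a deep $\dd'$ such that \eqref{trace} lies in $\dd$ as soon as one of its variables is replaced by an element of $\dd'$. Indeed, take for $\dd'$ the ideal generated by the scalar functions in a deep ideal which absorbs traces and lies in $\dd$.

In a multilinear product in $M$, call a variable \emph{small} if it occurs in the factor $M_0$. Label every other variable by the class of the vertex at which its arrow starts. The space $M[Y]$ is the direct sum of its components for the various labelings of $Y$. We call their elements \emph{homogeneous}. Substitutions respect this decomposition, and $\Pi$ is a homogeneous submodule.

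Let $N_1\subseteq\Pi$ be the span of the homogeneous components of the elements of $N$. Let $\widetilde N$ be the span of those homogeneous $t\in M[Y]$ which, for deep enough $\dd'$, are carried into $N_1$ whenever each variable $x$ with a label $v$ is replaced by an element of $(\dd')^v_{\deg x}$. These are homogeneous submodules with $N\subseteq N_1\subseteq\widetilde N$. We put
$$E=M/\widetilde N .$$
A deep enough substitution carries $M$ into $\Pi$, and it commutes with the $\lambda_i$ and $\rho_i$. Hence $\bb(\theta)M\subseteq\widetilde N$.

\begin{lemma}\label{values}
Let $t$ be a homogeneous element of $\Pi$ or $M$, and $\bar t$ its image in $\Pi/N$, $\Pi/N_1$ or $E$. At a diagonal point of $\Supp\bar t$ the small variables have value $0$, and the labeled variables have at most $m$ distinct values, zero included.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the polynomial ring in all the operators $\lambda_x,\rho_x,\lambda_i,\rho_i$. They commute and preserve $\Pi$.

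In $M$ the element $t$ is a sum of tensors of monomials, or of expressions \eqref{trace}. Each such tensor is killed by an ideal of $\mathcal R$ generated by linear forms. These forms say that $\lambda_x=\rho_x=0$ for small $x$, and that the following operators agree. For a vertex type: $\rho_x$ and $\lambda_{x'}$ for consecutive variables, $\lambda_i$ and $\lambda_x$ for the first variable of the $i$-th factor, and $\rho_i$ and $\rho_x$ for the last. For a simple type: all the operators attached to one factor and to its variables.

Let $\mathfrak c$ be the product of these ideals. Then $\mathfrak c+\bb\mathcal R$ kills $\bar t$, and $\mathcal R/\mathfrak c$ is finite over $F[\lambda_x,\rho_x]$. So every point of $\Supp\bar t$ lifts to a common zero of $\mathfrak c$ and $\bb$. If the point is diagonal, then for some tensor all variables of the $i$-th factor have the value $\lambda_i=\rho_i$, for each $i$. Now use Lemma \ref{filtration}(2).
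\end{proof}

\begin{lemma}\label{comparison}
If $E$ is of finite type, so is $\Pi/N$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{basic}(2) first to $\Pi/N_1\to E$ and then to $\Pi/N\to\Pi/N_1$. By induction on $m$, it suffices to show that the three modules
$$M/(\Pi+\widetilde N),\qquad(\Pi\cap\widetilde N)/N_1,\qquad N_1/N$$
have rank less than $m$.

A homogeneous element of either of the first two is killed by the product of the $\lambda_x$ over its labeled variables. So at each diagonal point of its support some labeled variable has value $0$. By Lemma \ref{values} there are fewer than $m$ nonzero values.

For the third, let $n=\sum_\ell n_\ell$ be the decomposition of an element of $N[Y]$ according to labelings. Fix $\ell$, and let $Y_\ell$ be its set of labeled variables. For each $x\in Y_\ell$ substitute $\theta_vx$ for $x$, where $v$ is the label of $x$ and $\theta_v$ is the component of $\theta$ in $\Theta_v$. This shows that $\prod_{x\in Y_\ell}\lambda_x$ kills $\sum_{\ell'}n_{\ell'}$ modulo $N$, where $\ell'$ runs over the labelings which agree with $\ell$ on $Y_\ell$.

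Suppose that a diagonal point of the support of $n_\ell+N$ has at least $m$ distinct nonzero values. By Lemma \ref{values} its values are nonzero on $Y_\ell$ and zero elsewhere. So it lies in the support of $n_{\ell'}+N$ for some $\ell'$ with $Y_{\ell'}\supsetneq Y_\ell$. Then $Y_{\ell'}$ takes at least $m+1$ values, contrary to Lemma \ref{values}.
\end{proof}

\step{4} Let $\tau$ be a simple type. Embed $B$ in $M_D(F)$ by the regular representation. By the first fundamental theorem \cite{Pr}, the $GL_D$-equivariant multilinear maps of matrices are spanned by the expressions \eqref{trace}. So restriction to $B$ maps them onto $\widehat A$.

\begin{lemma}\label{tracealgebra}
The module $\widehat A$ is of finite type.
\end{lemma}

\begin{proof}
The argument is the usual one for representation homology (compare \cite{BKR}). For fixed $i$, the Young diagrams occurring in $\widehat A(\CC)_i$ have boundedly many rows. So it suffices to show that $H_i(\widehat A)$ is finite dimensional when $U$ is.

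Let $\mathcal O$ be the ring of invariants of $\dim U$ matrices, which is noetherian and generated by traces of words. It acts on $\widehat A(\CC)$ by chain maps. Each $\widehat A(\CC)_i$ is a quotient of a module of covariants, so it is finitely generated over $\mathcal O$. Multiplication by $\Tr(xyw)$ is null-homotopic, a homotopy being multiplication by $\Tr([x|y]w)$. The quotient of $\mathcal O$ by the traces of the words of length at least $2$ is finite dimensional, because $\Tr(x^k)=0$ for all $k\geq2$ forces $\Tr(x)=0$. The lemma follows.
\end{proof}

A \emph{trace submodule} of $M$ is a homogeneous submodule which is closed under substituting elements of $\widehat A$ for the labeled variables. The remark after \eqref{trace} shows that $\widetilde N$ is one.

\begin{lemma}\label{acc}
Trace submodules of $M$ satisfy the ascending chain condition.
\end{lemma}

\begin{proof}
We adapt the argument of Sam and Snowden \cite{SS} for the category of surjections. Let $Y$ be an ordered set of labeled variables. For a surjection $\alpha:Y\to\{1,\dots,a\}$ let $\mathcal P_\alpha$ be the tensor product over $j$ of the spaces of all multilinear maps $M_D(F)^{\alpha^{-1}(j)}\to M_D(F)$. Let $\mathcal P_\alpha^0$ be its subspace of $GL_D^a$-invariants.

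The part of a trace submodule $L$ with labeled variables $Y$ pulls back to a subspace of $\bigoplus_\alpha\mathcal P_\alpha^0\otimes M_0$. Order the $\alpha$ lexicographically, and let $L_\alpha\subseteq\mathcal P^0_\alpha\otimes M_0$ be the space of leading components in position $\alpha$.

Regard $\alpha$ as a word, which also records the degrees of the variables. Call $\beta$ an \emph{extension} of $\alpha$ if it is obtained by inserting letters, each inserted $j$ coming after the first $j$ of $\alpha$. Let $t_j$ be an invariant multilinear scalar function of the inserted variables with letter $j$. Substitute $t_jx$ for the first variable $x$ with $\alpha(x)=j$. Since the new variables come after $x$, leading components go to leading components. Hence $t_1\cdots t_aL_\alpha\subseteq L_\beta$.

Let $L^+_\beta\subseteq\mathcal P_\beta\otimes M_0$ be the sum of the spaces $t_1\cdots t_aL_\alpha$, over all ways of writing $\beta$ as an extension and over \emph{all} multilinear scalar functions $t_j$. The Reynolds operator shows that the invariants of $L^+_\beta$ are exactly $L_\beta$.

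The spaces $\mathcal P_\beta$ have monomial bases indexed by words $\omega$ in a finite alphabet. Each variable contributes its degree, its letter $j$ and a matrix position, and one further symbol records the $a$ output positions. Order each basis lexicographically. The leading coefficients at $\omega$ of the elements of $L^+_\beta$ form a $T$-submodule $L(\omega)\subseteq M_0$, and $L(\omega)\subseteq L(\omega')$ if $\omega'$ is an extension of $\omega$. Two nested trace submodules with the same $L(\omega)$ for all $\omega$ are equal.

Extension is a well-quasi-order, by Higman's lemma \cite{Hi} applied after marking the first occurrence of each $j$. So an infinite strictly ascending chain of trace submodules would give one in $M_0$. But $M_0$ is noetherian.
\end{proof}

Consider all quotients $M'/L$, where $M'$ is a finite direct sum of modules of the same form as $M$ and $L$ is a trace submodule. By Lemma \ref{tracealgebra}, $M'$ is of finite type. By Lemma \ref{acc}, $L$ is generated as a trace submodule by finitely many homogeneous elements. Substituting elements of $\widehat A$ for their labeled variables, and elements of $\Omega/J$ for their small variables, with $J$ small, exhibits $L$ as another such quotient. Induction on $i$ and the long exact sequence show that $H_i(M'/L)$ is bounded for all of them.

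In particular $E$ is of finite type. This proves Proposition \ref{types} for simple types, for every finite group.

\step{5} Let $\Gamma$ be a $T$-ideal containing a nonzero ordinary identity, and $W$ a finitely generated $\Gamma$-module. We show that $W$ is of finite type, using Kemer's passage to superalgebras.

Fix $i$. By the hook theorem \cite{AR} and the Littlewood--Richardson rule, there is $h$ such that all Young diagrams occurring in $W(\CC)_i$ lie in the $(h,h)$-hook. By \cite{BR} it suffices to show that $H_i(W)$ is finite dimensional when $U$ is a superspace with $h$ even and $h$ odd basis vectors of each degree.

For a $\mathbb Z_2\times G$-graded space $V$ put $W^s(V)=W(V)$, where on the right $V$ is regarded as a superspace. This is a finitely generated $T$-module for the group $\mathbb Z_2\times G$, and $H_i(W)(U)=H_i(W^s)(U)$. Let $V$ have dimension $h+i+1$ in each degree. Let $L\subseteq W^s$ consist of the elements which vanish under all substitutions from $\Omega(V)$. Then $L(\CC(U))_j=0$ for $j\leq i+1$, so $H_i(W^s)(U)=H_i(W^s/L)(U)$.

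The algebra $(\Omega/\Gamma)^s(V)$ is affine. It is PI, since it embeds in the tensor product of $\Omega/\Gamma$ with the Grassmann algebra \cite{Re}. Its graded identities kill $W^s/L$. By $(*)$, Step 4 and Lemma \ref{nilpotent}, the module $W^s/L$ is of finite type. Hence so is $W$.

\step{6} Now let $\Sigma$ consist of vertex types. If none of them has an infinite vertex, then $(\Omega/R)_e$ is PI. Hence $\Omega/R$ is PI \cite{BC}, and Step 5 applies. Otherwise we choose the maximal element $\tau$ to have an infinite vertex. By Steps 1--3 it remains to show that $E$ is of finite type.

Let $z$ be an additional variable of degree $g$. Let $X_{v,g}[Y]$ be the part of $E[Y\cup\{z\}]$ in which $z$ has label $v$. Then $X_{v,g}$ is a finitely generated $R$-module, in which $z$ is held fixed.

\begin{lemma}\label{right}
If $vg$ is an infinite vertex, then the map
$$\pi:\bigoplus_h X_{v,gh}(V)\otimes V_h\longrightarrow X_{v,g}(V),\qquad f(z)\otimes x\mapsto f(zx),$$
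is injective.
\end{lemma}

\begin{proof}
It suffices to consider a multilinear relation $\sum_xf_x(zx)=0$ in $E$. By Lemma \ref{separation} with $\Lambda=\Omega_e$, we have $f_x(zqx)=0$ for each $x$, where $q$ is a nonzero polynomial in new variables of degree $e$.

Let $t\in M$ lift a homogeneous component of $f_x$, and put $u=vg$. Then $t(zqx)\in\widetilde N$. So for some deep $\dd'$, the element $t$ is carried into $N_1$ when $z$ is replaced by a path in $\dd'\,q((\dd')^u_e)\,\dd'$ and the other labeled variables by elements of $\dd'$. Since $\tau(u)=0$, Lemma \ref{deep}(3) shows that these paths span a space containing $(\dd'')^v_{\deg(zx)}$ for some deep $\dd''$. Hence $t\in\widetilde N$ and $f_x=0$.
\end{proof}

For $vg$ infinite let $Q_{v,g}$ be the cokernel of $\pi$. It is a finitely generated $R$-module, spanned by the products in which $z$ is the last variable of one of the first $a$ tensor factors.

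\begin{lemma}\label{Q}
The modules $Q_{v,g}$ are of finite type.
\end{lemma}

\begin{proof}
We first bound the rank. Let $f\in X_{v,g}[Y]$ have image $\bar f$ in $Q_{v,g}$. The operator $\rho_z$ acts as zero on $Q_{v,g}$. Since projections of arrangements are closed, a diagonal point $\mu$ of $\Supp\bar f$ lifts to a point of $\Supp f$ with $\rho_z=0$ and $\lambda_z=c$, for some $c$. Apply a polynomial $\phi\in tF[t]$ which sends $c$ to $0$ and fixes the other values of $\mu$. We obtain a diagonal point of $\Supp f$ at which the labeled variable $z$ has value $0$. By Lemma \ref{values} it has at most $m-1$ nonzero values.

Thus $\bar f$ has rank at most $m$. If $\bar f$ is also killed by $\lambda_z$, we may take $c=0$, and then $\bar f$ has rank less than $m$.

Next we bound the level. The module $Q_{v,g}$ is generated by the tensors
$$y_1\otimes\cdots\otimes y_iz\otimes\cdots\otimes y_a\otimes m_0,\qquad y_1\otimes\cdots\otimes z\otimes\cdots\otimes y_a\otimes m_0,$$
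where $v_ig_i$ is infinite and $m_0$ runs over generators of $M_0$. If $l=0$ there are no such tensors and we are done. A tensor of the second kind has fewer than $l$ open variables. If $v$ is finite, the same holds for a tensor of the first kind, since $y_i$ is then closed. So for finite $v$ the module $Q_{v,g}$ is of finite type, by induction on $l$.

To treat infinite $v$, put $Q=\bigoplus Q_{v,g}$. The substitutions $z\mapsto xz$ act on $Q$, mapping $Q_{vh^{-1},hg}$ to $Q_{v,g}$ when $\deg x=h$. Let $Q'$ consist of the elements killed by $z\mapsto dz$ for all $d$ in some deep ideal. It is a submodule, stable under these substitutions, and it has rank less than $m$. Put $\overline Q=Q/Q'$, and let $\overline Q_\infty$ be the sum of its components with $v$ infinite. The other components have rank at most $m$ and level less than $l$, so they are of finite type.

For infinite $v$ the map
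$$\nu:\bigoplus_hV_h\otimes\overline Q_{vh^{-1},hg}(V)\longrightarrow\overline Q_{v,g}(V),\qquad x\otimes f(z)\mapsto f(xz),$$
is injective. Indeed, if $\sum_xf_x(xz)=0$, then $f_x(xqz)=0$ by the mirror image of Lemma \ref{separation}. So a lift of $f_x$ to $Q$ is killed by $z\mapsto dz$ for all $d\in\langle y\rangle_v\langle q\rangle_v\dd'$, with $\dd'$ deep, and it therefore lies in $Q'$. The cokernel of $\nu$ is generated by the tensors of the second kind, so it is of finite type.

We now show by induction on $i$ that $H_i(\overline Q)$ is bounded. Evaluate $\nu$ on $\CC$ and filter its image by the weight of the generator in the left factor. The piece of weight $k$ contributes to $H_i$ through $H_{i-k+1}(\overline Q)$, which is bounded for $k\geq2$. So in all large weights $n$,
$$H_i(\overline Q)_n=H_i(\overline Q_\infty)_n\subseteq U\cdot H_i(\overline Q)_{n-1},$$
where $U$ acts by the substitutions $z\mapsto xz$. The substitution $z\mapsto xyz$ is null-homotopic, by means of $z\mapsto[x|y]z$. Using the inclusion twice we get $H_i(\overline Q)_n=0$ for large $n$.

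Thus $\overline Q$ is of finite type, and so $Q'$ is finitely generated. By induction on $m$ it is of finite type, and hence so is $Q$.
\end{proof}

We can now compute with the multilinear part of $E(\CC)$. If a generator $[u_1|\cdots|u_k]$ is small, call its letters small. If it has label $v$, give $u_j$ the label $Kv\deg(u_1\cdots u_{j-1})\in K\backslash G$. The differential preserves the labels of the letters, so the complex is a direct sum over their labelings. Call a letter $u$ with label $w$ \emph{special} if $w\deg u$ is an infinite vertex.

Consider first the summands without special letters. Let $E'\subseteq E$ be the submodule spanned by the homogeneous elements in which the arrow of some labeled variable ends at an infinite vertex. These summands are also summands of $(E/E')(\CC)$. The module $E/E'$ is small: apply Lemma \ref{deep}(1) to a deep ideal inside $\langle y\rangle_w$, with $w$ infinite. So their $i$-th homology vanishes in large weights.

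Finally consider a summand with a special letter $u$. Filter it by the number of letters which precede $u$ in the generator containing $u$. The associated graded complex is a direct sum over the possible sequences $u_1,\dots,u_k$ of these letters. Put $z=[u_1|\cdots|u_k|u]$, and let $v$ and $g$ be its label and degree. Then $vg$ is infinite.

The terms in which $z$ itself is a generator form a subcomplex, given by $X_{v,g}(\CC)$ in the remaining letters. In each of the other terms $u$ lies in a generator $[u_1|\cdots|u_k|u|b_1|\cdots|b_s]$ with $s\geq1$. The part of the differential which maps these terms to the subcomplex replaces that generator by $z\,[b_1|\cdots|b_s]$. Up to signs it is the map $\pi$, evaluated on the space of generators of $\CC$.

By Lemma \ref{right} this map is injective. So the homology of the graded piece is a direct summand of that of $Q_{v,g}(\CC)$, shifted by $k$ in homological degree and by $k+1$ in weight. Only $k\leq i$ contributes to $H_i$, and there are finitely many modules $Q_{v,g}$. By Lemma \ref{Q} the $i$-th homology vanishes in large weights, uniformly over the summands.

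Thus $E$ is of finite type. This completes the proof of Proposition \ref{types}, and with it the proofs of Theorem \ref{main} and of the main theorem.

\section{Consequences}

Theorem \ref{main} says more than the existence of a finite basis. Together with Lemma \ref{basic}(3) it gives the following.

\begin{corollary}
Let $G$ be finite. Every finitely generated $T$-module is noetherian, and has a resolution by finite direct sums of modules $\Omega_{g_1}\otimes\cdots\otimes\Omega_{g_r}$. In particular, for any $G$-graded algebra, the relations among a finite basis of its graded identities are finitely generated, as are the relations among those relations, and so on.
\end{corollary}

The main theorem also applies to many gradings by infinite groups.

\begin{corollary}
Let $G$ be a residually finite group and $S\subseteq G$ a finite subset. The varieties of $G$-graded algebras with support in $S$ satisfy the descending chain condition. Hence each is defined by finitely many identities together with the identities $x_g=0$, $g\notin S$.
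\end{corollary}

\begin{proof}
Choose a finite quotient $\overline G$ of $G$ in which $S\cup S^2$ embeds. Then the $G$-gradings with support in $S$ are the same as the $\overline G$-gradings with support in the image of $S$. Now apply the main theorem to $\overline G$.
\end{proof}

\begin{remark}
None of the hypotheses of the main theorem can simply be omitted.
\begin{enumerate}
\item In positive characteristic it fails already for trivial $G$ \cite{Be2}.
\item For $G=\mathbb Z$, the $T$-ideal generated by the variables of nonzero degree is not finitely generated. To see this, use one dimensional algebras with zero product, placed in large degree.
\item The group cannot be replaced by a finite semigroup. Take the semigroup $\{a,b,0\}$ in which every product is $0$. A variable of degree $a$ or $b$ can then be replaced only by linear combinations of variables. So none of the monomials $x_1y_1\cdots y_nx_2$, with $\deg x_i=a$ and $\deg y_i=b$, follows from the others.
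\end{enumerate}
\end{remark}

\end{document}
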